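# Finite classical polar spaces of large rank have no ovoids

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there is an absolute constant $r_0$ such that no finite classical polar space of rank at least $r_0$ has an ovoid. For hyperbolic quadrics and Hermitian varieties of odd projective dimension, the earlier non-existence results need the rank to grow with the characteristic. We show that partial ovoids in these spaces are exponentially smaller than ovoids, uniformly in the field. It follows that for each $m\ge1$ there are no $m$-ovoids in sufficiently large rank, over any finite field.

## 1. Introduction

A *partial ovoid* of a finite classical polar space is a set of pairwise non-collinear points. An *$m$-ovoid* is a set meeting every generator in exactly $m$ points, and an *ovoid* is a $1$-ovoid. Deciding which polar spaces have ovoids is a basic problem of finite geometry.

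**Previous results.** Thas [T] excluded ovoids in $W(2r-1,q)$ for $r\ge3$, and in $Q^-(2r+1,q)$ and $H(2r,q^2)$ for $r\ge2$. Gunawardena and Moorhouse [GM] excluded them in $Q(2r,q)$ for $r\ge4$.

This leaves $Q^+(2r-1,q)$ and $H(2r-1,q^2)$, where an ovoid would have $q^{r-1}+1$ and $q^{2r-1}+1$ points respectively. Let $p$ be the characteristic. Blokhuis and Moorhouse [BM] and Moorhouse [M] excluded ovoids in these two families when, respectively,
$$p^{r-1}>\binom{p+2r-2}{2r-1}-\binom{p+2r-4}{2r-1},\qquad p^{2r-1}>\binom{p+2r-2}{2r-1}^2-\binom{p+2r-3}{2r-1}^2 .$$
These bounds, and their refinements in [AS], say nothing for fixed $r$ and large $p$. To my knowledge, no rank had been excluded for all $q$ in either family.

For $m$-ovoids there are strong lower bounds on $m$ in $W(2r-1,q)$, $Q^-(2r+1,q)$ and $H(2r,q^2)$ [BKLP], and a congruence condition in $Q^-(2r+1,q)$ [GMP]. For all polar spaces, Bamberg, Bishnoi, Ihringer and Ravi [BBIR] proved $m\log_p(2r+2+p)\ge(r-1)/(p-1)$. This too is vacuous for large $p$.

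**New results.**

**Theorem 1.** *There is an absolute constant $r_0$ such that no finite classical polar space of rank $r\ge r_0$ has an ovoid.*

**Theorem 2.** *There are absolute constants $c>0$ and $n_0$ such that the following hold for all $n\ge n_0$ and all prime powers $q$.*

* *Every partial ovoid of $H(n-1,q^2)$ has at most $e^{-cn}q^{n-1}$ points.*
* *Every partial ovoid of $Q^+(2n-1,q)$ has at most $e^{-cn}q^{n-1}$ points.*

**Theorem 3.** *If a finite classical polar space of rank $r$ has an $m$-ovoid with $m\ge1$, then $m\ge r-r_0+2$.*

The exponent of $q$ in the Hermitian bound cannot be lowered (Section 7). We do not compute the constants, and small ranks such as $Q^+(9,q)$ and $H(5,q^2)$ are not settled here.

**Outline.** Sections 3 and 4 prove an inverse theorem, uniform in the field: a distribution that is almost invariant under many scalars is close to a subspace over a subfield. Section 5 uses it to show that a large partial ovoid concentrates on a coset of such a subspace. Section 6 finds two orthogonal points in that coset.

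## 2. Tools

All vector spaces are finite, random variables take finitely many values, and implied constants are absolute. A set used as a random variable means its uniform distribution. We write $\mathbf H$ for entropy and $\mathbf I$ for mutual information. Using independent copies, define
$$d[X;Y]=\mathbf H(X-Y)-\tfrac12\mathbf H(X)-\tfrac12\mathbf H(Y),\qquad \rho(X,Y)=\mathbf H(X+Y)-\mathbf H(Y).$$

An *ensemble* $\mathbf X=(X|Z)$ is the random conditional law of $X$ given $Z$. Its *members* are the laws $(X|Z=z)$. Entropies and distances of ensembles are averages over independently chosen members.

We use the following standard facts. For (E1)–(E4) see [GGMT, GMT].

* **(E1)** $d$ is symmetric, satisfies the triangle inequality, and $|\mathbf H(X)-\mathbf H(Y)|\le2d[X;Y]$. If $d[X;X]=0$, then $X$ is uniform on a coset of a subgroup.
* **(E2)** $d[X;(Y|Z)]\le d[X;Y]+\frac12\mathbf I(Y;Z)$.
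* **(E3)** For a homomorphism $\pi$, $\ d[X;Y]\ge d[\pi X;\pi Y]+d[(X|\pi X);(Y|\pi Y)]$.
* **(E4)** For possibly dependent $A,B$,
$$\mathbb E_{z\sim A+B}\,d[(A|A+B=z);(B|A+B=z)]\le3\mathbf I(A;B)+2\mathbf H(A+B)-\mathbf H(A)-\mathbf H(B).$$
* **(E5)** $\rho(X,Y)=\mathbf I(X;X+Y)$ is concave in the law of $X$. It does not increase if a homomorphism is applied to both variables, or if an independent summand is added to $Y$. Also $\rho(X,Z)\le\rho(X,Y)+\rho(Y,Z)$, and for possibly dependent $A_1,A_2$,
$$\rho(A_1+A_2,Y)\le\rho(A_1,Y)+\rho(A_2,Y)+\rho(Y,Y).$$

The last inequality follows by data processing from $\mathbf I(A_1,A_2;A_1+Y_1,A_2+Y_2)\le\rho(A_1,Y)+\rho(A_2,Y)$, where $Y_1,Y_2$ are independent copies of $Y$.

Let $U$ be a symmetric random variable in a vector space over $F$. The *height* of $t\in F$ is $h(t)=h_U(t)=\rho(tU,U)$. Thus $h(0)=0$. For $t\ne0$ we have $h(t)=d[U;tU]$ and
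$$\begin{gathered}h(-t)=h(t^{-1})=h(t),\qquad h(1)\le2h(t),\\ h(st)\le h(s)+h(t),\qquad h(s+t)\le h(s)+h(t)+h(1).\end{gathered}\tag{1}$$

For $K\ge2$, a *$K$-approximate group* is a symmetric set $S\ni0$ such that $S+S$ is covered by $K$ translates of $S$.

* **(A1)** If $d[X;X]\le\log K$, then $d[X;S]=O(\log K)$ for some $K^{O(1)}$-approximate group $S$. This is [GMT, Proposition 1.2] combined with the sumset estimates of [TV, Chapter 2].
* **(A2)** For $K$-approximate groups $S,S'$, the following are equivalent up to replacing $K$ by $K^{O(1)}$: (i) $d[S;S']\le\log K$; (ii) $|S\cap(x+S')|\ge K^{-1}\sqrt{|S||S'|}$ for some $x$; (iii) each is covered by $K$ translates of the other. This follows from Ruzsa's covering lemma.
* **(A3)** If a symmetric probability measure $\nu$ satisfies $\|\nu*\nu\|_2\ge\|\nu\|_2/K$, then it gives mass at least $K^{-O(1)}$ to a translate of a $K^{O(1)}$-approximate group of size at most $K^{O(1)}\|\nu\|_2^{-2}$ [BGGT, Proposition A.1]. All norms use counting measure.

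## 3. Almost invariance under a whole field

For $X$ in a vector space over a finite field $k$, put $D(X)=\max_{t\in k^*}d[X;tX]$.

**Theorem 4.** *There is a $k$-subspace $H$ with $d[X;H]=O(D(X))$.*

The implied constant does not depend on $k$. We use the sum and fibre operations of Gowers, Green, Manners and Tao [GGMT], with scalar invariance replacing bounded torsion. The first lemma is an approximate version of the Bergman–Lenstra theorem [BL].

**Lemma 5.** *If $D(X)\le D$ and $d[X;X]\le10^{-6}D$, then some $M$ has $d[X;M]\le3D$ and $D(M)\le D/50$.*

*Proof.* Put $\kappa=10^{-3}$. For $|u|\le1/4$ define
$$\Phi_u(M)=\mathbb E_{t\in k^*}d[M;tX]-u(\mathbf H(M)-\mathbf H(X)),\qquad \varphi(u)=\min_M\Phi_u(M)\le D.$$
By (E1), $\Phi_u(M)\ge\frac12\mathbb E_td[M;tX]$. So every minimiser has $d[X;M]\le3D$ and $|\mathbf H(M)-\mathbf H(X)|\le4D$. In particular $\varphi$ is $4D$-Lipschitz. Telescoping over $u\in\kappa\mathbb Z\cap(-1/4,1/4)$ gives a $u$ with
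$$2\varphi(u)-\varphi(u+\kappa)-\varphi(u-\kappa)\le32\kappa^2D.$$

Let $M$ minimise $\Phi_u$, fix $s\in k^*$, and put $\delta=d[M;sM]$. With primes denoting independent copies, set $M^+=M-sM'$ and $M^-=(M|M^+)$. Their entropies are $\mathbf H(M)\pm\delta$. Both $X-X'$ and $(X|X-X')$ are within $\frac32d[X;X]$ of $X$, by (E5) and (E2). Applying (E3) to $(M,sM')$, $(tX,tX')$ and the difference map therefore gives
$$d[M^+;tX]+d[M^-;tX]\le d[M;tX]+d[sM;tX]+3\kappa^2D.$$
Averaging over $t$ yields $\varphi(u+\kappa)+\varphi(u-\kappa)\le2\varphi(u)+3\kappa^2D-2\kappa\delta$. Hence $\delta\le18\kappa D$. ∎

Call an ensemble *invariant* if, for each $t\in k^*$, dilating its random member by $t$ leaves the distribution of that member unchanged. The conditional entropy of a linear form in independent copies of such an ensemble depends only on the number of non-zero coefficients, and is non-decreasing in that number. Write $d(\mathbf X)=d[\mathbf X;\mathbf X]$.

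**Lemma 6.** *There is an absolute $\eta>0$ such that for every invariant $\mathbf X$ there is an invariant $\mathbf X'$ with $d(\mathbf X')\le(1-\eta)d(\mathbf X)$ and $d[\mathbf X;\mathbf X']=O(d(\mathbf X))$.*

*Proof.* Put $d=d(\mathbf X)$, and assume $d>0$. From two independent copies of $\mathbf X=(X|Z)$ form the invariant ensembles
$$\mathbf X^+=(X_1+X_2|Z_1,Z_2),\qquad\mathbf X^-=(X_1|X_1+X_2,Z_1,Z_2).$$
Their entropies are $\mathbf H(\mathbf X)\pm d$. They are within $3d/2$ of $\mathbf X$, and $d(\mathbf X^+)+d(\mathbf X^-)\le2d$ by (E3).

Fix a large integer $a$, put $b=2^a$, and take $\eta$ small in terms of $a$. Write $o(d)$ for an error of at most $C(a)\eta d$. We may assume that every descendant $\mathbf Y$ obtained by at most $b$ operations $\pm$ has $d(\mathbf Y)\ge(1-\eta)d$. By induction these all have $d(\mathbf Y)=d+o(d)$. So each of the first $b+1$ operations changes the entropy by $\pm d+o(d)$.

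Take independent copies $(X_\omega,Z_\omega)$ for $\omega\in\{0,1\}^b$, and condition on all the $Z_\omega$ throughout. Put
$$S=\sum_\omega X_\omega,\qquad Q_i=\sum_\omega\omega_iX_\omega,\qquad P_j=Q_1+\dots+Q_j,\qquad e=\mathbf H(\mathbf X)+(b-2)d.$$
Let $\mathcal F_i$ list the sums of the $X_\omega$ with prescribed $\omega_1,\dots,\omega_{i-1}$. It determines $S,Q_1,\dots,Q_{i-1}$.

Both $(Q_i|S)$ and $(Q_i|\mathcal F_i)$ are descendants obtained by $b-1$ operations $+$ and one operation $-$. So both have entropy $e+o(d)$. Therefore
$$\sum_i\mathbf H(Q_i|S)-\mathbf H(Q_1,\dots,Q_b|S)=o(d),\qquad \mathbf H(P_j|S)\ge e-o(d).$$
Invariance gives $\mathbf H(P_b|S)\le\mathbf H(P_b)\le\mathbf H(S)=e+2d+o(d)$. Hence some $j\in\{1,2,4,\dots,b/2\}$ has $\mathbf H(P_{2j}|S)-\mathbf H(P_j|S)\le3d/a$.

Put $A=P_j$ and $B=P_{2j}-P_j$. Then $\mathbf H(A|S)=\mathbf H(B|S)$ and $\mathbf I(A;B|S)=o(d)$. Let $\zeta$ denote a value of $(S,A+B,(Z_\omega))$, and let $A_\zeta$ be the corresponding conditional law. By (E4) and the triangle inequality,
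$$\mathbb E_\zeta\, d[A_\zeta;A_\zeta]\le14d/a.$$
Also $\mathbb E_\zeta\mathbf H(A_\zeta)=\mathbf H(A,B|S)-\mathbf H(A+B|S)\ge e-d$.

Let $\mathbf S$ be the ensemble of $S$. The difference of $A$ and an independent copy of $S$ is a linear form in at most $2^{b+1}$ copies of $\mathbf X$, so its entropy is at most $e+3d+o(d)$. Thus $\mathbb E_\zeta d[A_\zeta;\mathbf S]\le3d$.

By Markov's inequality, some $\zeta$ has $d[A_\zeta;A_\zeta]\le42d/a$ and $d[A_\zeta;\mathbf S]\le9d$. Since $\mathbf S$ is invariant, $D(A_\zeta)\le18d$. For large $a$, Lemma 5 gives $M$ with $D(M)\le d/2$ and $d[M;\mathbf X]=O(d)$. Take $\mathbf X'=(tM|t)$ with $t$ uniform in $k^*$. ∎

*Proof of Theorem 4.* Iterate Lemma 6, starting from $(tX|t)$. We get invariant ensembles $\mathbf X_i$ with $d(\mathbf X_i)\to0$ and $d[X;\mathbf X_i]=O(D(X))$. Choose members $Y_i$ with $d[X;Y_i]=O(D(X))$ and $d[Y_i;\mathbf X_i]\le3d(\mathbf X_i)$. Then $D(Y_i)\to0$.

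A subsequential limit $Y$ has $D(Y)=0$. By (E1) it is uniform on a coset of a subgroup $H$, and $tH=H$ for all $t\in k^*$. ∎

By (1) and binary expansion, $h(t)=O(h(1)\log p)$ on $\mathbb F_p$. So every symmetric $U$ in characteristic $p$ has a subgroup $H$ with
$$d[U;H]=O(d[U;U]\log p).\tag{2}$$

## 4. Almost invariance under many scalars

**Theorem 7.** *There is an absolute constant $C_*\ge2$ with the following property. Let $U$ be a symmetric random variable in a vector space over a finite field $F$, and let $B\ge2$. Suppose $T\subseteq F$ has $|T|\ge C_*$ and $h_U(t)\le B\log|T|$ for all $t\in T$. Then there are a subfield $k$ with $|k|\ge|T|^{1/2}$ and a $k$-subspace $H$ such that*
$$d[U;H]\le B^{C_*}\log|k|.$$

We first treat very small heights by a sum–product argument in the style of [BKT].

**Lemma 8.** *There is $c_0>0$ such that the following holds. Suppose $1\in T\subseteq F^*$, $|T|\ge1/c_0$, and $d[X;tX]\le c_0\log|T|$ for all $t\in T$. Then $d[X;R]=O(\log|T|)$ for some $\mathbb F_p(T)$-subspace $R$.*

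*Proof.* By (A1) and (A2) there is a $K$-approximate group $S$, with $K=(2|T|^{c_0})^{O(1)}$ and $d[X;S]\le\log K$, such that each $tS$ with $t\in T$ is covered by $K$ translates of $S$. For small $c_0$, $|T|$ exceeds any required fixed power of $K$.

Call a set *small* if it is covered by $K^{O(1)}$ translates of $S$. For non-zero $s\in T-T$ the set $sS$ is small, and so is $s^{-1}S$ by (A2).

Let $R$ consist of the vectors $v$ for which some translate of $S$ contains $tv$ for at least $2K$ values $t\in T$. By pigeonhole:

$(*)$ If a small set contains $tv$ for at least $|T|K^{-O(1)}$ values $t\in T$, then $v\in R$.

Let $v\in R$, with witnessing set $J\subseteq T$, and let $T_1\subseteq T$ be non-empty. For each $t\in T_1$, the vectors $tt'v$ with $t'\in J$ lie in $K$ translates of $S$. So at least a proportion $1/(2K)$ of the pairs $(t',t'')\in J^2$ have $t'\ne t''$ and $t(t'-t'')v\in S+S$. Hence, for some non-zero $s\in T-T$,
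$$tv\in s^{-1}(S+S)\quad\text{for at least }|T_1|/(2K)\text{ values }t\in T_1.$$
Apply this successively to $v,v'\in R$ and use $(*)$. It gives $v+t_0v'\in R$ for each $t_0\in T$. So $R$ is an $\mathbb F_p(T)$-subspace.

For each $t\in T$, at least $1/K$ of the pairs $x,x'\in S$ have $t(x-x')\in S+S$. By averaging and $(*)$, at least $1/(2K)$ of the pairs have $x-x'\in R$. Thus $|R|\ge|S|/(2K)$.

Finally, $R\subseteq\bigcup_s s^{-1}(S+S)$, so $|R+S|\le|T|^2K^{O(1)}|S|$. Therefore $d[S;R]=O(\log|T|)$. ∎

### Proof of Theorem 7

We may assume that $B$ and $\ell=\log|T|$ are large, that $1\in T\subseteq F^*$, and that $T$ generates $F$. Put
$$L=\log|F|,\qquad\lambda=B^2\ell.$$
By Theorem 4, it suffices to find a subfield $k$ with $|k|\ge|T|/2$ on which $h\le B^{O(1)}\log|k|$.

**Step 1: reductions.** Suppose $h\le\mu$ on a set $\Sigma$ with $|\Sigma|\ge2$. Let $R$ be the set of quotients of differences of elements of $\Sigma$. Either $R$ is a subfield, of size at least $|\Sigma|$, or some $\xi\in(R+R)\cup RR$ lies outside $R$. In the second case $|\Sigma+\xi\Sigma|=|\Sigma|^2$. By (1), $h\le2^b\mu$ on the resulting subfield or set, where $b\ge1$ is absolute.

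Iterating $O(\log B)$ times gives a criterion.

$(\dagger)$ We are done if there are a subfield $F_1$ and a set $\Sigma\subseteq F_1$ with $|\Sigma|\ge|T|/2$, such that $\log|F_1|$ and $\max_\Sigma h$ are both at most $B^{O(1)}\log|\Sigma|$.

We may therefore assume that
$$\text{every subfield }k\text{ containing at least half of }T\text{ has }\log|k|>B^3\ell.\tag{3}$$
In particular $L>B^3\ell$.

Let $P$ be a power of two with $B^6\le P<2B^6$, and put $\Lambda=P^b\lambda$. Apply the squaring step $\log_2P$ times to $T$. If a subfield appears we are done. So we may also assume
$$\log|\{t:h(t)\le\Lambda\}|\ge P\ell.\tag{4}$$

**Step 2: a dichotomy in dimension one.** We claim that there are absolute $c_1,C_1>0$ with the following property. Let $\mathbf X$ be an $F$-valued ensemble and put $\delta_t=d[\mathbf X;t\mathbf X]$. If $\max_{t\in T}\delta_t\le\lambda$ and $\mathbb E_{t\in T}\delta_t\le c_1\ell$, then
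$$\mathbf H(\mathbf X)\le C_1\ell\quad\text{or}\quad\mathbf H(\mathbf X)\ge L-C_1\ell.\tag{5}$$

Indeed, $T'=\{t\in T:\delta_t\le2c_1\ell\}$ contains at least half of $T$. It contains $1$ because $\delta_1\le2\min_t\delta_t$. Choose a member $X_0$ with $d[X_0;\mathbf X]\le\delta_1$. Then $d[X_0;tX_0]\le6c_1\ell$ on $T'$.

Lemma 8 gives a subspace $R\subseteq F$ over $k=\mathbb F_p(T')$ with $d[\mathbf X;R]=O(\ell)$. For $t\in T$, the number $d[R;tR]$ is a multiple of $\log|k|$ and is at most $\lambda+O(\ell)$. It vanishes by (3). So $R$ is $0$ or $F$, and (E1) gives (5).

**Step 3: many scalars of small relative height.** A *state* is a triple $(Z,Y,x)$ where

* $Z$ is a random variable jointly distributed with $U$;
* $Y=U_0+s_1U_1+\dots+s_jU_j$, with $s_i\in F$ and independent copies $U_i$ of $U$, independent of $(U,Z)$;
* $x\ge\lambda$ is a real number.

For a state, define
$$E=\mathbf I(U;Z),\qquad g(t)=\mathbf I(U;tU+Y|Z),\qquad\Sigma=\{t\in F:g(t)\le x\}.$$
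If $j+1\le B$, then (E5) gives $\rho(tY,Y)\le(j+1)h(t)\le\lambda$ for $t\in T$. We shall find a state with
$$\log|\Sigma|\ge8x,\qquad j+1\le B,\qquad E+\mathbf H(Y)-\mathbf H(U)\le B^{O(1)}L.\tag{6}$$

There are two moves for each $s\in F$.

* *Observing $s$* appends $sU+Y'$ to $Z$, where $Y'$ is a fresh copy of $Y$. This increases $E$ by $g(s)$. Call the new function $g_s$.
* *Adding $s$* replaces $Y$ by $Y+sU_{j+1}$. This increases $\mathbf H(Y)$ by $\mathbf I(U;sU+Y)\le E+g(s)$. Call the new function $g^s$.

When $j+1\le B$ we have the following analogues of the Marsaglia–Styan inequalities for the rank of a sum of matrices [MS]:
$$g(s+t)+g_{s+t}(t)\le g(s)+g(t)+2\lambda,\qquad g(s+t)\ge g_t(s)+g^s(t)-5\lambda.\tag{7}$$

To prove them, put $O_u=uU+Y$ for $u=s,t,s+t$, and $O_*=tU+Y+sU'$. Each observation uses its own copy of $Y$, and $U'$ is a fresh copy of $U$. The observations are independent given $(U,Z)$, so $\mathcal I(\cdot)=\mathbf I(U;\cdot\,|Z)$ is monotone and submodular on sets of them.

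Since $O_s+O_t-O_{s+t}$ has entropy at most $\mathbf H(Y)+2\lambda$, adjoining any one of these three observations to the other two increases $\mathcal I$ by at most $2\lambda$. This gives the first inequality in (7). Considering $O_*-O_t$ and $O_*-O_{s+t}$ in the same way gives
$$\mathcal I(O_t,O_*)\le g(t)+\lambda,\qquad\mathcal I(O_{s+t},O_*)\le g(s+t)+2\lambda.$$
The second inequality follows from
$$\begin{aligned}g(t)+g_t(s)+g^s(t)&\le\mathcal I(O_t,O_{s+t})+\mathcal I(O_*)+2\lambda\\&\le\mathcal I(O_t,O_*)+\mathcal I(O_{s+t},O_*)+2\lambda.\end{aligned}$$

Now put $\beta=1/(2b)$, $\gamma=P\ell/(2\Lambda)$ and $\Theta=2L/\gamma$. Note that $B^{-O(1)}\le\gamma\le1$. Define the increasing concave functions
$$\Gamma_0(x)=\Lambda^{1-\beta}x^\beta,\qquad\Gamma(x)=\Gamma_0(x)+\frac{x\Theta}{x+\Theta}.$$
The choice of $P$ gives
$$\gamma\Gamma_0(x)\ge\tfrac12B\lambda(x/\lambda)^\beta.\tag{8}$$
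For a small absolute $\eta>0$, define the *score* of a state by
$$\Psi=e^{-\eta(j+E/\Theta)}\,\frac{\log|\Sigma|}{\Gamma(x)}.$$
Start with $Z$ constant, $Y=U_0$ and $x=\Lambda$. By (4), this state has score at least $\gamma$.

Consider any state with $\Psi\ge\gamma$ and $\log|\Sigma|<8x$. Since $\log|\Sigma|\le L$, we have $x<\Theta$, and so $\Gamma(x)\ge x/2$. It follows that $e^{-\eta(j+E/\Theta)}\ge\gamma/16$. Together with (8), this gives
$$j+E/\Theta=O(\log B),\qquad B\lambda/2\le\log|\Sigma|<8x.\tag{9}$$
We show that its score can be increased using at most one move.

Suppose first that $g_s(t)\le0.8x$ for at least a quarter of the pairs $(s,t)\in\Sigma^2$, or that the same holds for $g^s(t)$. Make the corresponding move for a suitable $s\in\Sigma$, and replace $x$ by $0.8x$. Then $|\Sigma|$ drops by a factor of at most $4$, the quantity $j+E/\Theta$ increases by at most $1$, and $\Gamma(0.8x)\le(1-c)\Gamma(x)$ for an absolute $c>0$. For small $\eta$, the score increases by a constant factor.

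Otherwise, (7) shows that at least half of the pairs have $1.5x\le g(s+t)\le2x+2\lambda$. So for some $x_+\in[1.5x,2x+2\lambda]$, at least a proportion $\lambda/(2x)$ of the pairs have $x_+-\lambda\le g(s+t)\le x_+$. By (7), these pairs satisfy
$$g_{s+t}(t)\le x_-:=2x+3\lambda-x_+.$$
Let $u$ be their most frequent sum. Form one new state by replacing $x$ by $x_+$. Form another by observing $u$ and replacing $x$ by $x_-$; here $E$ increases by at most $3x$. The corresponding sets satisfy
$$\log|\Sigma_+|+\log|\Sigma_-|\ge2\log|\Sigma|-\log(2x/\lambda).$$
Let $\Psi'$ be the larger of the two new scores. Since $\log|\Sigma|\ge\gamma\Gamma(x)$, we get
$$2\Gamma(x)-\gamma^{-1}\log(2x/\lambda)\le\frac{\Psi'}{\Psi}\left(\Gamma(x_+)+e^{3\eta x/\Theta}\Gamma(x_-)\right).\tag{10}$$

Put $G=\Gamma_0(x)+x^2/\Theta$. By concavity, for an absolute $c'>0$,
$$\Gamma(x_+)+\Gamma(x_-)\le\Gamma(1.5x)+\Gamma(0.5x+3\lambda)\le2\Gamma(x)-c'G+6\lambda\Gamma(x)/x.$$
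By (8) and (9), both $\lambda\Gamma(x)/x$ and $\gamma^{-1}\log(2x/\lambda)$ are $O(G/B)$. Also $(e^{3\eta x/\Theta}-1)\Gamma(x_-)=O(\eta G)$. For small $\eta$ and large $B$, (10) therefore gives
$$\Psi'/\Psi\ge1+\frac{c'G}{4\Gamma(x)}\ge1+\frac{c'\lambda}{4\Gamma(\Theta)}.$$

Scores are at most $L/\Gamma(\lambda)$, so the process stops, at a state with $\log|\Sigma|\ge8x$. Every earlier state satisfies (9), and each addition increases $\mathbf H(Y)$ by $O(\Theta\log B)$. This proves (6).

**Step 4: from relative heights to heights.** Fix a state satisfying (6). For an $F$-subspace $W$ and $w\notin W$, consider the ensemble
$$\mathbf Y_{W,w}=(Y\bmod W\mid Y\bmod (W+Fw)).$$
After translating its members, we regard it as $F$-valued. By (E3), $d[\mathbf Y_{W,w};t\mathbf Y_{W,w}]\le\lambda$ for $t\in T$.

Start with $W=0$. Whenever the average of these distances exceeds $c_1\ell$ for some $w$, adjoin $w$ to $W$. By (E3), each such step lowers $\mathbb E_{t\in T}d[Y\bmod W;tY\bmod W]$ by at least $c_1\ell$. So we stop with $\dim W=O(B^2)$. By (5), for every $w\notin W$ the entropy $\phi(w)=\mathbf H(\mathbf Y_{W,w})$ is at most $C_1\ell$ or at least $L-C_1\ell$. Put
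$$\mathcal G=W\cup\{w\notin W:\phi(w)\ge L-C_1\ell\}.$$

Let $\tau$ be uniform on $\Sigma$ and independent of $(U,Z,Y)$. Let $(U',Y')$ be a conditionally independent copy of $(U,Y)$ given $(\tau,Z,\tau U+Y)$. Put $v=U-U'$, so that $Y'=Y+\tau v$.

Given $\tau=t$, the law of $(Z,U,U',Y)$ has Kullback–Leibler divergence $g(t)$ from the law in which $U,U',Y$ are independent given $Z$. The latter law does not depend on $t$. Hence
$$\mathbf I(\tau;v,Y)\le x.\tag{11}$$
Data processing also gives $\mathbf I(U;U')\le E+x$.

Let $Y_w=(Y'|v=w)$ and define
$$a(w)=\log|\Sigma|-\mathbf H(\tau|Y,v=w)+\rho(Y_w,Y)\ge0.$$
By (11) and (E5), $\mathbb Ea(v)\le x+\lambda\le\frac14\log|\Sigma|$.

For $w\notin W$, use bars for reduction modulo $W$ and $\pi$ for reduction modulo $W+Fw$. With $Y''$ an independent copy of $Y$,
$$\mathbf H(\tau|Y,v=w)\le\mathbf H(\bar Y_w|\pi Y_w)\le\mathbf H(\bar Y_w+\bar Y''|\pi(Y_w+Y''))\le\phi(w)+\rho(Y_w,Y).$$
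Thus $a(w)\ge\log|\Sigma|-C_1\ell\ge\frac12\log|\Sigma|$ outside $\mathcal G$. Consequently $\Pr(v\in\mathcal G)\ge1/2$.

Let $A=(v|v\in\mathcal G)$. We have $\rho(v,U)\le3\lambda$ and $\mathbf H(v)\ge\mathbf H(U)-E-x$. So (E2), applied to the indicator of $v\in\mathcal G$, gives
$$d[U;A]\le2d[U;v]+\log2\le B^{O(1)}L.$$

Take $A$, a copy $Y_1$ of $Y$, and a uniform $\theta\in F$, all independent. Let $(\theta',Y_2)$ be a conditionally independent copy of $(\theta,Y_1)$ given $(A,\bar Y_1+\theta\bar A)$. Put $\sigma=\theta-\theta'$. Since $A\in\mathcal G$,
$$\mathbf H(\sigma)\ge\mathbf H(\theta|A,\bar Y_1+\theta\bar A)\ge L-C_1\ell.$$
Also $\sigma A\equiv Y_2-Y_1\pmod W$, so $\rho(\sigma A,Y)\le3\lambda+\log|W|$.

For $A_s=(A|\sigma=s)$, (E1) and (E5) give
$$h(s)\le\rho(U,A_s)+\rho(sA_s,U)\le2d[U;A_s]+\rho(sA_s,Y)+\mathbf H(Y)-\mathbf H(U).$$
Average over $s\sim\sigma$, using (E2) and the concavity of $\rho$. This gives $\mathbb Eh(\sigma)\le B^{O(1)}L$.

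By Markov's inequality, $\sigma$ lies with probability at least $7/8$ in a set $\Sigma'$ on which $h\le B^{O(1)}L$. Then $\log|\Sigma'|\ge\mathbf H(\sigma)-L/8-\log2\ge L/2$. Criterion $(\dagger)$ completes the proof. ∎

## 5. Large partial ovoids concentrate on a subspace

From now on $F=\mathbb F_{q^2}$, and $V=F^n$ carries a non-degenerate Hermitian form $\langle\cdot,\cdot\rangle$, linear in the first variable. Put
$$N=q^n=|V|^{1/2},\qquad\psi(t)=\exp(2\pi i\operatorname{Tr}_{F/\mathbb F_p}(t)/p).$$
Let $\psi_0$ be the analogous character of $\mathbb F_q$. For $s\in\mathbb F_q$,
$$\psi_0(s\langle x+y,x+y\rangle)=\psi_0(s\langle x,x\rangle)\,\psi_0(s\langle y,y\rangle)\,\psi(s\langle x,y\rangle).\tag{12}$$

Let $\mathcal O$ be a partial ovoid. A *section* is a set of non-zero vectors representing distinct points of $\mathcal O$. In a section, $\langle x,y\rangle=0$ exactly when $x=y$.

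Call $\mathcal O$ *$f$-structured* if there are a subfield $k\subseteq F$, a $k$-subspace $H$, and a section $S$ contained in a coset of $H$, such that
$$N|k|^{-f}\le|H|\le N|k|^f,\qquad|S|\ge N|k|^{-f}/q.$$

**Proposition 9.** *There is an absolute $C$ such that, if $K_0\ge C$, $n\ge C\log K_0$ and $|\mathcal O|\ge N/(qK_0)$, then $\mathcal O$ is $O(\log K_0)$-structured.*

We pass from bilinear bias to additive structure, as in the theory of approximate duality [BZ]. Write $\hat\mu(y)=\sum_x\mu(x)\psi(\langle x,y\rangle)$. Let $\mu_S$ be the uniform measure on $S$, and let $\mu^\circ$ be the law of the difference of two independent samples from $\mu$. Define
$$\Delta(\mu,\mu')=\sum_{x,x'}\mu(x)\mu(x')|\hat\mu'(x-x')|^2.$$
This is symmetric in $\mu,\mu'$. For a probability measure $\mu'$, the map $\mu\mapsto\Delta(\mu,\mu')^{1/2}$ is a translation-invariant seminorm. It is at most $\|\mu\|_1$ and is monotone on non-negative functions.

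For probability measures and $|\alpha|,|\alpha'|\le1$, Cauchy–Schwarz and Parseval give
$$\begin{gathered}\left|\mathbb E_{x\sim\mu,y\sim\mu'}\alpha(x)\alpha'(y)\psi(\langle x,y\rangle)\right|^4\le\Delta(\mu,\mu')\le N^2\|\mu\|_2^2\|\mu'\|_2^2,\\ \Delta(\mu^\circ,\mu')\ge\Delta(\mu,\mu')^2.\end{gathered}\tag{13}$$

Call $S$ *$K$-flat* if $\|\mu_S^\circ\|_2^2\le K/N$. This is a bound on $\|\hat\mu_S\|_4$, so it is preserved by dilations and disjoint unions. A subset of density $\delta$ in a $K$-flat set is $K\delta^{-4}$-flat.

Call $(S,U)$ *$K$-good* if $S$ is $K$-flat and lies in a translate of the $K$-approximate group $U$, and $|U|\le KN$. This forces $|U|\ge N/K^2$.

**Lemma 10.** *Let $(S,U)$ be $K$-good and let $S'$ be $K$-flat. Suppose $t,t'\in F^*$ and that $\Delta(\mu_S,\mu_{tS})$ and $\Delta(\mu_S,\mu_{t'S'})$ are at least $1/K$. Then a translate of $U$ contains at least a proportion $K^{-O(1)}$ of $(t'/t)S'$. If $S'=S$, then $h_U(t'/t)=O(\log K)$.*

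*Proof.* Put $U_2=U+U$, $\mu_1=\mu_{tS}^\circ$ and $\mu_2=\mu_{t'S'}^\circ$. For any $J>0$, flatness gives
$$\mu_S^\circ\le(J/N)1_{U_2}+e_J,\qquad e_J\ge0,\quad\|e_J\|_1\le K/J.\tag{14}$$
By (13), $\Delta(\mu_S^\circ,\mu_i)\ge K^{-4}$. Taking $J=2K^3$ and using the seminorm properties gives $\Delta(\mu_{U_2},\mu_i)\ge K^{-O(1)}$ for $i=1,2$.

Let $\phi=|\hat\mu_1|^2$. For some $a_0$, the function $w(a)=\mu_{U_2}(a)\phi(a-a_0)$ has mass at least $K^{-O(1)}$. Since $\phi$ is positive definite and $\phi(0)=1$, the kernel $\phi(a-a')-\phi(a-a_0)\phi(a'-a_0)$ is positive semidefinite. The Schur product theorem gives
$$\Delta(\mu_{U_2},\mu_1*\mu_2)\ge\Delta(w,\mu_2).$$
The right side is at least $K^{-O(1)}$, because $\|w\|_11_{U_2}\le w*1_{U_2+U_2}$. By (13), $\|\mu_1*\mu_2\|_2^2\ge K^{-O(1)}/N$.

Apply (14) to $\mu_1$, with $J$ a larger power of $K$, and bound the error by Young's inequality. We obtain
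$$\|\mu_{tU_2}*\mu_2\|_\infty\ge\|\mu_{tU_2}*\mu_2\|_2^2\ge K^{-O(1)}/N.$$
So $\mu_2$ gives mass at least $K^{-O(1)}$ to a translate of $tU_2$, which proves the first assertion. If $S'=S$, apply (14) to $\mu_2$ as well and use (A2). ∎

*Proof of Proposition 9.* For a section $S$, define
$$b_S(t)=\max_{|\alpha|,|\alpha'|\le1}\left|\mathbb E_{x,y\in S}\alpha(x)\alpha'(y)\psi(t\langle x,y\rangle)\right|,\qquad\mathcal M(S)=\sum_{t\in F}b_S(t)^{1/2}.$$

**Claim.** *Suppose $|S|\ge|\mathcal O|/2$, $\mathcal M(S)\le M$ and $K_0\le M\le q^2K_0$. Then there is an $M^{O(1)}$-good pair $(S^*,U^*)$ in which $S^*$ is a section with $|S^*|\ge(1-1/M)|S|$.*

First, $S$ is flat. Every vector of $S$ is isotropic, so by (12)
$$\|\mu_S^\circ\|_2^2\le\frac1{|S|}\Pr_{x,y,z\in S}(x+y-z\text{ is isotropic})\le\frac1{q|S|}\sum_{s\in\mathbb F_q}b_S(s)\le\frac{2M^2}N.$$

Next, let $S_1,S_2\subseteq S$ have densities $\delta_1,\delta_2\ge M^{-O(1)}$. Since $n\ge C\log K_0$, both have at least $2q^2$ elements. Put $\beta(t)=\mathbb E_{x\in S_2,y\in S_1}\psi(t\langle x,y\rangle)$. The partial ovoid property gives
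$$\sum_{t\in F}\beta(t)=\frac{q^2|S_1\cap S_2|}{|S_1||S_2|}\le\frac12.$$
As $\beta(0)=1$, we have $\sum_{t\ne0}|\beta(t)|\ge1/2$. Also $|\beta(t)|\le b_S(t)/(\delta_1\delta_2)$. So some $t\ne0$ has $|\beta(t)|\ge\delta_1\delta_2/(4M^2)$, and by (13)
$$\Delta(\mu_{S_1},\mu_{tS_2})\ge M^{-O(1)}.\tag{15}$$

Take $S_1=S_2=S$ and put $\nu=\mu_S^\circ$. By (13), $\Delta(\nu*\nu,\mu_{tS}^\circ)\ge M^{-O(1)}$, and hence
$$M^{-O(1)}/N\le\|\nu*\nu\|_2^2\le\|\nu\|_2^2\le2M^2/N.$$
Now (A3) gives an $M^{O(1)}$-good pair $(S_1,U)$, where $S_1\subseteq S$ has density at least $M^{-O(1)}$.

Let $S_2\subseteq S$ have density at least $1/M$. Apply (15) to $(S_1,S_1)$ and to $(S_1,S_2)$, and then apply Lemma 10. This gives a subset of $S_2$, of density at least $M^{-O(1)}$, with a dilate contained in a translate of $U$.

Remove such subsets from $S$ until fewer than $|S|/M$ vectors remain. Let $S^*$ be the union of the dilated pieces. It is an $M^{O(1)}$-flat section contained in $X+U$, where $X$ is symmetric, contains $0$, and has size at most $M^{O(1)}$. Taking $U^*=X+U$ proves the Claim.

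Say that $(S^*,U^*)$ is $K$-good, where $M\le K\le M^{O(1)}$. Suppose $i\ge1$ and that $t,t'\ne0$ both have $b_{S^*}\ge K^{-i}$. By (13) and Lemma 10, $t'/t$ belongs to
$$T_i=\{u:h_{U^*}(u)\le C'i\log K\},$$
where $C'\ge1$ is absolute. Fix a large absolute constant $B$, and take $C$ large in terms of $B$. There are two cases.

*Case 1: $|T_i|>K^{C'i/B}$ for some $i$.* Theorem 7 gives a subfield $k$ with $|k|\ge K^{1/(2B)}$ and a $k$-subspace $H$ with $d[U^*;H]=O(\log|k|)$. By (A2), $U^*$ is covered by $|k|^{O(1)}$ cosets of $H$, and $|H|$ is within a factor $|k|^{O(1)}$ of $N$. So $\mathcal O$ is $O(1)$-structured.

*Case 2: $|T_i|\le K^{C'i/B}$ for all $i$.* Then
$$\mathcal M(S^*)\le1+\sum_{i\ge1}K^{C'i/B-(i-1)/2}\le M^{1/2}.$$

Start with a section representing all of $\mathcal O$ and with $M=\max(q^2,K_0)$. While $M\ge K_0^2$, either Case 1 finishes the proof or we replace $(S,M)$ by $(S^*,M^{1/2})$. The total proportion of points lost is at most $\sum1/M\le2/K_0$, so the Claim always applies.

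If we reach $M<K_0^2$, the Claim gives a $K_0^{O(1)}$-good pair $(S^*,U^*)$. By (2), there is an $\mathbb F_p$-subspace $H$ with $d[U^*;H]=O(\log K_0\log p)$. By (A2), $\mathcal O$ is $O(\log K_0)$-structured. ∎

## 6. Structured partial ovoids have bounded dimension

**Proposition 11.** *If $\mathcal O$ is $f$-structured and $f$ exceeds a suitable absolute constant, then $n\le90f+4$.*

*Proof.* Choose witnesses $k,H,S$ with $|k|$ as large as possible. Put $\kappa=|k|$ and $\varepsilon=(f/4)^{-1/C_*}$. Then $\varepsilon$ is small and $\varepsilon f$ is large.

**Step 1: few forms have low rank.** We claim that
$$|\{t:h_H(t)\le a\log\kappa\}|\le\kappa^{\varepsilon a}\qquad(a\ge f).\tag{16}$$
Otherwise Theorem 7, with $B=1/\varepsilon$, gives a subfield $k'$ with $|k'|\ge\kappa^2$ and a $k'$-subspace $H'$ with $d[H;H']\le(f/4)\log|k'|$. Then $H\cap H'$ has index at most $|k'|^{f/2}$ in both $H$ and $H'$. So $k'$, $H'$ and a subset of $S$ are also witnesses, contradicting maximality.

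For a $k$-subspace $G$, let $R_G(t)$ be the rank on $G$ of the $k$-sesquilinear form $\operatorname{Tr}_{F/k}(t\langle x,y\rangle)$. Let $H^\perp$ be the annihilator of $H$ under $\psi(\langle\cdot,\cdot\rangle)$. For $t\ne0$,
$$d[tH;H^\perp]=\log(N/|H|)+R_H(t)\log\kappa\le(f+R_H(t))\log\kappa.$$
So if non-zero $t,t'$ have $R_H\le a$, then $h_H(t'/t)\le2(a+f)\log\kappa$. If $G\le H$ has codimension $D$, then $R_H\le R_G+2D$. Therefore (16) gives
$$|\{t:R_G(t)\le a\}|\le\kappa^{5\varepsilon(a+D+f)},\qquad\sum_{t\in F}\kappa^{-R_G(t)/10}\le\kappa^{6\varepsilon(D+f)}.\tag{17}$$

**Step 2: an extremal coset.** Put $\nu=1/(2C_*)$ and $\Gamma(a)=Aa^{1-\nu}+a/10$. Here $A$ is a large absolute constant, and $f$ is large in terms of $A$.

Consider cosets $z+G$ meeting $S$, where $G\le H$ is a $k$-subspace of codimension $D$. Define
$$\delta=\frac{q|S\cap(z+G)|}{|G|},\qquad Z(G)=\sum_{t\in F}\kappa^{-\Gamma(R_G(t))},$$
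$$W_0=\{t:\psi(t\langle u,y\rangle)=1\text{ for all }u\in G,\ y\in z+G\}.$$
Choose the coset to maximise
$$\Phi=\log_\kappa\delta+\log_\kappa|W_0|+\frac{\log_\kappa Z(G)}{200\varepsilon}-\frac D{10}.$$

Counting isotropic vectors by Gauss sums, using (12), gives $\delta\le\sum_{s\in\mathbb F_q}\kappa^{-R_G(s)/2}$. So by (17), each of $\delta$, $|W_0|$ and $Z(G)$ is at most $\kappa^{6\varepsilon(D+f)}$. Hence $\Phi\le(D+f)/20-D/10$.

The original coset has $\Phi\ge-2f$. It follows that $D\le41f$ and $\delta\ge\kappa^{-3f}$. Thus $S'=S\cap(z+G)$ satisfies
$$|S'|\ge N\kappa^{-45f}/q.\tag{18}$$

Neither $Z$ nor $|W_0|$ decreases on passing to a smaller coset. So for each $G'\le G$ of codimension $e$, maximality has two consequences.

* **(i)** Each coset of $G'$ contains at most a proportion $\kappa^{-0.9e}$ of $S'$.
* **(ii)** On passing to the coset of $G'$ containing the most points of $S'$, the second and third terms of $\Phi$ together increase by at most $e/10$.

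Write $R=R_G$, $Z=Z(G)$ and $W=\{t:R(t)=0\}$. Then $W$ is a $k$-subspace containing $W_0$. The subspace
$$G'=\{u\in G:\psi(t\langle u,z\rangle)=1\text{ for all }t\in W\}$$
has codimension $e=\dim_k(W/W_0)$. On each of its cosets in $z+G$, the new $W_0$ contains $W$. So (ii) gives $e\le e/10$, that is, $W=W_0$.

Since the vectors of $S'$ are isotropic,
$$\psi(t\langle x,y\rangle)=\psi(t\langle x-y,y\rangle)=1\qquad(t\in W,\ x,y\in S').\tag{19}$$

**Step 3: the forms of rank zero dominate $Z$.** Let $G_s$ be the intersection of the left and right kernels in $G$ of the form attached to $s$. Write $R_s=R_{G_s}$. Its codimension is at most $2R(s)$, so (ii) gives
$$Z(G_s)\le\kappa^{40\varepsilon R(s)}Z.\tag{20}$$
We also have
$$R(s+t)+R_{s+t}(t)\le R(s)+R(t),\qquad R(s+t)\ge R_s(t)+R_t(s).\tag{21}$$
For the first inequality, the common left kernel of $s$ and $t$ has codimension at most $R(s)+R(t)-R(s+t)$ in the left kernel of $s+t$. For the second, pull the form of $s+t$ back to $G_s\oplus G_t$. It is block diagonal, with blocks of ranks $R_s(t)$ and $R_t(s)$.

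Define
$$w(s,t)=\kappa^{-\Gamma(R(s))-40\varepsilon R(s)-\Gamma(R_s(t))}.$$
By (20), $\sum_{s,t}w(s,t)\le Z^2$.

Suppose $R(s)=R(t)=a$ with $1\le a\le f$. By (21), one of the following holds:

* $R_s(t)\le3a/4$;
* $R_t(s)\le3a/4$;
* $y=R(s+t)$ lies in $[3a/2,2a]$ and $R_{s+t}(t)\le2a-y$.

The function $a^{1-\nu}$ is increasing and strictly concave. So, for an absolute $c>0$, one of $w(s,t)$, $w(t,s)$ and $w(s+t,t)$ is at least
$$\kappa^{-2\Gamma(a)+cAa^{1-\nu}-80\varepsilon a}.$$
Moreover $80\varepsilon a\le a^{1-\nu}$, since $\varepsilon f^\nu\to0$ as $f\to\infty$.

Let $Z_a$ be the contribution to $Z$ of the forms of rank $a$. Summing over the pairs $(s,t)$ gives, for large $A$,
$$Z_a^2\le3Z^2\,2^{-(cA-1)a^{1-\nu}}\quad(1\le a\le f),\qquad\text{and so}\qquad\sum_{1\le a\le f}Z_a\le Z/20.$$
For $a>f$, (17) and $D\le41f$ give $Z_a\le2^{-a/20}$. These terms sum to at most $1/20\le Z/20$. Therefore
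$$|W|=Z_0\ge0.9Z.\tag{22}$$

If $s\notin W$, then every form in $W+ks$ vanishes on $G_s$. Hence $Z(G_s)\ge\kappa|W|\ge\kappa^{1/2}Z$. By (20), $R(s)\ge1/(80\varepsilon)$. As $\varepsilon$ is small,
$$\Gamma(R(s))\le0.4R(s)\qquad(s\notin W).\tag{23}$$

**Step 4: counting orthogonal pairs.** Put $\beta(t)=\mathbb E_{x,y\in S'}\psi(t\langle x,y\rangle)$, and write $x=z+u$, $y=z+v$. Up to unimodular factors depending only on $u$ or only on $v$, the summand is $\psi(t\langle u,v\rangle)$.

This is a perfect pairing between two quotients of $G$ of size $\kappa^{R(t)}$, so its matrix has operator norm $\kappa^{R(t)/2}$. By (i), the image of $\mu_{S'-z}$ in either quotient has squared $\ell^2$-norm at most $\kappa^{-0.9R(t)}$. Thus $|\beta(t)|\le\kappa^{-0.4R(t)}$.

By (19), (22) and (23),
$$\frac{q^2}{|S'|}=\sum_{t\in F}\beta(t)\ge|W|-(Z-|W|)\ge\frac89.$$
So $|S'|\le q^3$. Together with (18) and $\kappa\le q^2$, this gives $n\le90f+4$. ∎

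## 7. Proofs of the main theorems

*Proof of Theorem 2.* Let $\mathcal O$ be a non-empty partial ovoid of $H(n-1,q^2)$. Put $K_0=\max(C,q^{n-1}/|\mathcal O|)$, with $C$ a large absolute constant. Either $n<C\log K_0$, or Propositions 9 and 11 apply. In both cases $n=O(\log K_0)$. For large $n$, this is the Hermitian bound.

For even $n$, the quadratic form $\langle x,x\rangle$ on $F^n$, viewed over $\mathbb F_q$, defines $Q^+(2n-1,q)$. Its polar form is $\operatorname{Tr}_{F/\mathbb F_q}\langle x,y\rangle$. A partial ovoid of this quadric therefore gives a Hermitian partial ovoid of the same size.

For odd $n$, each point of $Q^+(2n-1,q)$ is collinear with at least a proportion $1/(2q)$ of the points, not counting itself. So some point $P\notin\mathcal O$ is collinear with at least $|\mathcal O|/(2q)$ points of $\mathcal O$. These project injectively to a partial ovoid of $Q^+(2n-3,q)$ in $P^\perp/P$. The even case gives the bound after decreasing $c$. ∎

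*Proof of Theorem 1.* In large rank, ovoids of $H(2r-1,q^2)$ and $Q^+(2r-1,q)$ would exceed the bounds of Theorem 2. The other families are covered by [T] and [GM]. ∎

*Proof of Theorem 3.* We use the quotient construction for weighted ovoids from [GMP]. Suppose $\mu$ gives non-negative integer weights to the points of a polar space of rank $r\ge r_0+m-1$, with total weight $m\ge1$ on each generator. We derive a contradiction by induction on $m$.

If every weight is $0$ or $m$, then the support of $\mu$ is an ovoid, contradicting Theorem 1. Otherwise choose $P$ with $0<\mu(P)<m$. Give each line $\ell$ of the polar space through $P$ the weight $\mu(\ell)-\mu(P)$. In the quotient space, of rank $r-1$, every generator then has weight $m-\mu(P)$. This contradicts the induction hypothesis. ∎

**Sharpness in $q$.** Let $p\equiv3\pmod4$ and $F=\mathbb Z[i]/(p)$, and use the form $x_1\bar y_2+x_2\bar y_1+\sum_{j\ge3}x_j\bar y_j$. Take the vectors
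$$\left(1,\,-\tfrac12|x|^2+it,\,x\right),\qquad t\in\mathbb F_p,\quad x\in\mathbb Z[i]^{n-2},\quad|x|<\sqrt p/2.$$
The inner product of two of them has real part $-|x-x'|^2/2$, which is non-zero modulo $p$ when $x\ne x'$. When $x=x'$, the inner product is $i(t-t')$.

They therefore form a partial ovoid of $H(n-1,p^2)$. As $p\to\infty$, its size is
$$(1+o(1))\,\frac{(\pi/4)^{n-2}}{(n-2)!}\,p^{n-1}.$$
So no bound valid for all $q$ can save a power of $q$ over the Hermitian bound of Theorem 2.
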